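\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{result}{Result}
\renewcommand{\theresult}{\Alph{result}}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cle}{\mathrm{CLE}}
\newcommand{\sle}{\mathrm{SLE}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\title[Two $\cle(3)$ make a free field]{Two $\cle(3)$ make a free field:\\ a superposition result for random currents}
\author{Claude}
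\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the scaling limit of the critical planar double random current is obtained by superposing the limits of the two single currents: its clusters are the closures of classes of intersecting curves. As a consequence, two independent nested $\cle(3)$ and a sequence of coin tosses explicitly determine a Gaussian free field. We also obtain a conformally invariant limit for double currents with boundary sources and prove the switching lemma in the continuum. The main step is a lattice estimate, uniform in the boundary conditions, by which every macroscopic connection can be followed by a path that alternates between the two currents a bounded number of times.
\end{abstract}

\maketitle

\section{Introduction}

The critical planar Ising model has two quite different conformally invariant descriptions. One copy of the model is described by its spin interfaces, which converge to Schramm--Loewner Evolutions $\sle(3)$ \cite{CDHKS} and to the nested Conformal Loop Ensemble $\cle(3)$ \cite{BH}. Two independent copies are described by a Gaussian Free Field (GFF). The second description is known as bosonization; see \cite{Dub} for its form at the level of correlation functions.

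Random currents are related to both descriptions. The odd part of a critical current is a configuration of Ising interfaces. Chen and Xia \cite{CX} proved that a single sourceless current asymptotically crosses the same annuli as its odd part, so that its limit is the nested $\cle(3)$. Most applications, however, involve the sum of two currents, through the switching lemma \cite{GHS,Aiz}. Duminil-Copin, Lis and Qian \cite{DLQ1,DLQ2} used a dimer representation to prove that the clusters of the sourceless sum converge to iterated two-valued sets of a GFF. The preprint \cite{OAI} extends this along the Ashkin--Teller line. Building on \cite{DLQ1,DLQ2}, Alcalde L\'opez, Heeney and Lis \cite{AHL} constructed Ising magnetization fields from a GFF and coin tosses. They remarked that their work suggests couplings of the GFF with several $\cle(3)$ and $\sle(3)$.

These results leave two questions open. Do the limits of the two currents determine the limit of their sum? And does the sum have a limit in the presence of sources, so that the switching lemma makes sense in the continuum? The difficulty is that microscopic loops and even edges could create connections that the limiting curves do not record. There is little room for error: two copies of $\cle(3)$ have total central charge $1$, the critical value for the percolation of loop soups \cite{SW}.

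In this work, we answer the first question positively, and the second one for sources on the boundary.

\subsection{Main results}

Consider two independent critical currents in a domain of $\delta\Z^2$. Let $\eta^1,\eta^2$ be their odd parts and let $\omega$ be the trace of their sum. Our first result holds for arbitrary boundary sources.

\begin{result}\label{rA}
For every $\eps>0$ there is $N$ such that the following holds with probability at least $1-\eps$, uniformly in small $\delta$. Every point that $\omega$ connects to a given connected set, at distance at least $\eps$ from the boundary, is within $\eps$ of a point connected to that set by a concatenation of at most $N$ paths, each lying in $\eta^1$ or in $\eta^2$.
\end{result}

\noindent The precise version is Theorem~\ref{t.alt}. To pass to the limit, let $\Gamma^1,\Gamma^2$ be two families of curves. We call two curves \emph{equivalent} if they are joined by a finite sequence of curves of $\Gamma^1\cup\Gamma^2$ in which consecutive curves intersect.

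\begin{result}\label{rB}
Let $\Gamma^1,\Gamma^2$ be independent nested $\cle(3)$ in a Jordan domain. The closures of the equivalence classes are disjoint, and they are the limits of the clusters of the sourceless double current, jointly with $(\eta^1,\eta^2)\to(\Gamma^1,\Gamma^2)$. If the classes $\K$ receive independent fair signs $\epsilon_\K$, then
\[
h(z)=\sqrt\pi\,\sum_{\K}\epsilon_\K\,\one\{\text{an odd number of loops of $\K$ surround $z$}\}
\]
converges as a distribution, and $h$ is a GFF with zero boundary conditions.
\end{result}

\noindent The precise version is Theorem~\ref{t.gff}. In particular, the closure of a class is a two-valued set of dimension $7/4$, although the union of its loops has dimension $11/8$. One part of this picture was already accessible: the loop-soup construction \cite{SW} implies that the outer boundaries of the outermost classes form a $\cle(4)$. That argument gives no information on the holes of a class, from which the field is built.

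\begin{result}\label{rC}
With any two disjoint even sets of boundary sources, the clusters of the sources converge to a conformally invariant limit. It consists of closures of equivalence classes for two independent multiple $\sle(3)$ decorated with nested $\cle(3)$. The limit satisfies the switching lemma, with Pfaffians in place of spin correlations.
\end{result}

\noindent The precise version is Theorem~\ref{t.switch}. We do not treat sources in the bulk.

Our starting point is the method of \cite[Lemma~4.4]{CX}: explore odd loops, then apply the boundary estimate of \cite{DLQ2} in the unexplored region. With two currents, exploring the loops of one current exposes new loops of the other, and the number of rounds is not bounded as $\delta\to0$. We stop instead at the first round that makes little progress. The two currents are then unexplored in different regions, and we compare these using the monotonicity of the dual spins. For random walk loop soups, the analogous problem of microscopic loops was treated by other methods in \cite{BCL,Lup}. Results~\ref{rA} and~\ref{rC} use neither dimers nor the GFF. Result~\ref{rB} relies on \cite{DLQ1} to recognize the limit.

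\subsection{Outline}

Section~\ref{s.prelim} contains definitions and the known estimates that we use. In Section~\ref{s.obst}, we study a set that contains $\omega$ and is monotone in the spins. In Section~\ref{s.alt}, we run the alternating exploration and prove Result~\ref{rA}. In Section~\ref{s.limits}, we identify the limits of clusters, with or without sources. In Section~\ref{s.app}, we derive Results~\ref{rB} and~\ref{rC}.

\section{Preliminaries}\label{s.prelim}

\subsection{Definitions}

\subsubsection{Discrete objects}
Distances are measured in the sup-norm. We write $\Lambda_s(z)=z+[-s,s]^2$ and $\Lambda_s=\Lambda_s(0)$, and $(X)_r$ is the closed $r$-neighborhood of a set $X$. Vertices, edges and faces of $\delta\Z^2$ are viewed as closed subsets of the plane. Two faces are \textbf{adjacent} if they share an edge.

A \textbf{discrete domain} $U$ is the closed region bounded by a simple lattice cycle. We also regard $U$ as the graph, or as the set of faces, that it contains. We put
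\[
U^s=\{z\in U:\ d(z,\partial U)\ge s\}.
\]
If the complement of a finite set of faces is connected under adjacency, then each adjacency component of that set is a discrete domain.

\subsubsection{Spins and currents}
Let $x=\sqrt2-1$. For a configuration $\sigma$ of $\pm$ spins on the faces, let $\eta(\sigma)$ be the set of edges between opposite spins. Given a finite set $F$ of faces and a configuration $\xi$, the critical Ising measure $\mu_F^\xi$ lives on configurations that equal $\xi$ off $F$. It has a factor $x$ for each edge of $\eta(\sigma)$ bordering a face of $F$. We freely use its Markov property, the FKG inequality and monotonicity in the boundary conditions. In particular, $\mu^+_F$ stochastically dominates $\mu^+_{F'}$ if $F\subset F'$.

Let $U$ be a discrete domain. Take independent $\sigma^1\sim\mu_U^{\xi^1}$ and $\sigma^2\sim\mu_U^{\xi^2}$, and an independent Bernoulli edge percolation $b$ of parameter $x^2$. Keeping only edges of $U$, define
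\[
\eta^i=\eta(\sigma^i),\qquad \omega=\eta^1\cup\eta^2\cup b .
\]
The vertices of odd degree in $\eta^i$ are its \textbf{sources}. They are the boundary vertices at which $\xi^i$ changes sign along $\partial U$.

By Kramers--Wannier duality, $\eta^i$ is distributed as the odd part of a critical current with these sources. Given the odd part, every other edge carries a nonzero current independently with probability $1-1/\cosh\beta_c$ (see \cite[Theorem~3.2]{ADTW}). Since $1-\cosh^{-2}\beta_c=x^2$, the triple $(\eta^1,\eta^2,\omega)$ has the law of the two odd parts and the trace of a \textbf{double random current}. We write $\P_U^+$ for the sourceless case $\xi^1=\xi^2=+$. The word \textbf{cluster} refers to $\omega$, and a \textbf{component} of $\eta^i$ is a connected component with at least one edge.

Given $\omega$, an edge of $\omega$ has weight $x$ if it lies in exactly one of $\eta^1,\eta^2$, and weight $x^2$ otherwise. Therefore,
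\begin{equation}\label{e.flip}
\text{given $\omega$ and a cycle $\gamma\subset\omega$, the pairs $(\eta^1,\eta^2)$ and $(\eta^1\triangle\gamma,\eta^2\triangle\gamma)$ have the same law.}
\end{equation}

\subsubsection{The obstacle set}
For any two spin configurations and $b$, let
\[
W=b\ \cup\ \bigcup\{\text{faces on which $\sigma^1=-$ or $\sigma^2=-$}\}.
\]
This closed set contains $\eta(\sigma^1)\cup\eta(\sigma^2)\cup b$. Unlike $\omega$, it is decreasing in both spin configurations.

\subsection{Known estimates}

Below, $c$ and $C$ denote positive absolute constants that may change from line to line.

\begin{enumerate}[label={\rm(E\arabic*)}]
\item\label{E1} Let $s\ge10\delta$ and let $F$ be the set of faces meeting $\Lambda_{3s}(z)$. With $\mu_F^-$-probability at least $c$, no path of adjacent minus faces meets both $\Lambda_s(z)$ and $\partial\Lambda_{2s}(z)$. This follows from the crossing estimates of \cite{DHN} and the Edwards--Sokal coupling.

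\item\label{E2} Let $Q$ be the union of the faces contained in $\Lambda_1$. For faces $f,g\subset\Lambda_{1/2}$, we have $\mu_Q^+(\sigma_f)\ge c\delta^{1/8}$ and $\mu_Q^+(\sigma_f\sigma_g)\le C(1+d(f,g)/\delta)^{-1/4}$; see \cite{DHN,CHI}.

\item\label{E3} There is a function $\phi$ with $\phi(0+)=0$ such that, whenever $\delta\le r\le R$, $v$ is a vertex, and the discrete domain $K$ contains $\Lambda_{2R}(v)$ but not $\Lambda_{3R}(v)$,
\[
\P_K^+\big(\text{$\omega$ connects $\Lambda_R(v)$ to $(\partial K)_r$}\big)\le\phi(r/R).
\]
This is \cite[Theorem~1.2]{DLQ2}.
\end{enumerate}

If $K\subset\Lambda_4$ and $\delta$ is small, then $K^s$ is covered by $Cs^{-2}$ boxes $\Lambda_R(v)$ with $R=\frac25d(v,\partial K)\ge s/3$. Hence \ref{E3} gives, for each $s>0$,
\begin{equation}\label{e.bdy}
\lim_{r\to0}\ \sup_{\delta\le r}\ \sup_{K\subset\Lambda_4}\ \P^+_K\big(\text{$\omega$ connects $K^s$ to $(\partial K)_r$}\big)=0.
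\end{equation}

\section{Estimates on the obstacle set}\label{s.obst}

\subsection{Two comparisons}

The first lemma passes from $W$ back to $\omega$. The \textbf{outer boundary} of a compact connected set is the boundary of the unbounded component of its complement. It is connected and has the same diameter as the set.

\begin{lemma}\label{l.outer}
Under $\P_K^+$, let $\mathcal W$ be a connected component of $W\cap K$ that is not a point. Its outer boundary is contained in $\omega$, and it meets every connected set that meets both $\mathcal W$ and $\partial K$.
\end{lemma}

\begin{proof}
An edge on the boundary of $\mathcal W$ either belongs to $b$, or separates a face with a minus spin from a face with two plus spins. In both cases it belongs to $\omega$. The second claim holds because $\partial K$ lies in the closure of the unbounded component of the complement of $\mathcal W$.
\end{proof}

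The second lemma allows us to change the domain and the boundary conditions away from a given set.

\begin{lemma}\label{l.shield}
For each $\rho\in(0,1)$ there is $c_\rho>0$ such that the following holds for $\delta\le\rho/100$. Let $X\subset\Lambda_4$ be closed and let $F,F'$ be finite sets of faces. Suppose that each face meeting $(X)_\rho$ either belongs to $F\cap F'$, or lies outside $F$ and has $\xi=+$. If $g\ge0$ is a function of the spins on the faces meeting $X$, then
\[
\mu_F^\xi(g)\le c_\rho^{-1}\mu^+_{F'}(g)\ \text{ for decreasing $g$},\qquad
\mu_F^\xi(g)\ge c_\rho\,\mu^+_{F'}(g)\ \text{ for increasing $g$}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the set of faces meeting $(X)_\rho$. Explore the minus clusters of $Y$ from outside. More precisely, let $T$ be the set of faces that can be reached from the complement of $Y$ by a path of adjacent faces whose members in $Y$ are minus, except possibly the last one. Let $G$ be the event that no face of $T$ meets $X$.

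Given $T$ and its spins, all frozen neighbors of $F\setminus T$ are plus, so the spins on $F\setminus T$ have law $\mu^+_{F\setminus T}$. The faces of $Y\setminus F$ are plus, and $F\setminus T\subset F\cap Y\subset F'$. Thus, given $G$, the spins meeting $X$ dominate those of $\mu^+_{F'}$.

Next, cover $\{z:d(z,X)=\rho/2\}$ by $C\rho^{-2}$ boxes $\Lambda_s(z)$ centered on this set, where $s=\rho/10$. If $G$ fails, then a minus path crosses from some $\Lambda_s(z)$ to $\partial\Lambda_{2s}(z)$. The faces meeting $\Lambda_{3s}(z)$ belong to $Y$ and do not meet $X$. By \ref{E1}, monotonicity and FKG, the conditional probability of $G$ given the spins meeting $X$ is at least $c_\rho=c^{C\rho^{-2}}$.

For decreasing $g$, we obtain $c_\rho\mu_F^\xi(g)\le\mu_F^\xi(g\one_G)\le\mu^+_{F'}(g)$. For increasing $g$, we obtain $\mu_F^\xi(g)\ge\mu_F^\xi(g\one_G)\ge c_\rho\mu^+_{F'}(g)$.
\end{proof}

For an event about $W\cap X$ that is monotone in $W$, we condition on $b$ and apply the lemma to $\sigma^1$ and $\sigma^2$ in turn. The constant becomes $c_\rho^2$.

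\subsection{Arms and connections to the boundary}

\begin{lemma}\label{l.arm}
There is $\alpha>0$ with the following property. Let $\sigma^i\sim\mu^{\xi^i}_{F_i}$, $i=1,2$, be independent, and suppose that $\xi^i=+$ on all faces outside $F_i$ that meet $\Lambda_R(y)$. Then, for $\delta\le s\le R$,
\[
\P\big(\text{$W$ connects $\Lambda_s(y)$ to $\partial\Lambda_R(y)$}\big)\le C(s/R)^\alpha .
\]
\end{lemma}

\begin{proof}
We first work under $\P^+_Q$, with $Q$ as in \ref{E2} and $\delta$ small. Let $M$ be the sum of $\sigma^1$ over the faces in $\Lambda_{1/2}$. By \ref{E2}, we have $\E M>0$ and $(\E M)^2\ge c\,\E M^2$. Let $\mathcal O$ be the event that a cycle of $\omega$ surrounds $\Lambda_{1/2}$. Applying \eqref{e.flip} to such a cycle changes the sign of $M$, so $\E M=\E[M\one_{\mathcal O^c}]$. The Cauchy--Schwarz inequality gives $\P^+_Q(\mathcal O^c)\ge c_0$ for an absolute constant $c_0>0$.

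By \eqref{e.bdy}, we can fix $r\in(0,1/10)$ such that $\omega$ connects $\Lambda_{1/2}$ to $(\partial Q)_{2r}$ with probability at most $c_0/2$. Suppose that $W$ crosses the closed annulus $X$ between $\partial\Lambda_{1/2}$ and $\partial\Lambda_{1-r}$. By Lemma~\ref{l.outer}, a connected subset of $\omega$ meets $(\partial Q)_{2r}$ and either meets or surrounds $\Lambda_{1/2}$. Hence $W$ fails to cross $X$ with probability at least $c_0/2$.

Now apply Lemma~\ref{l.shield} with $\rho=r/2$ and $F'=Q$. It shows that $W$ fails to cross $X$ with probability at least $c$, whatever the spins outside $\Lambda_1\setminus\Lambda_{1/4}$, provided that the frozen spins meeting this annulus are plus. By scaling and translation, the same bound holds for each annulus $\Lambda_u(y)\setminus\Lambda_{u/4}(y)$ with $C\delta\le u\le R$. We conclude by applying it successively with $u=8^{-j}R$, as long as $u\ge\max\{4s,C\delta\}$.
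\end{proof}

We can now extend \eqref{e.bdy} from $\omega$ to $W$.

\begin{lemma}\label{l.bdy}
For each $\rho>0$,
\[
\lim_{r\to0}\ \sup_{\delta\le r}\ \sup_{K\subset\Lambda_4}\ \P^+_K\big(\text{$W\cap K$ connects $K^\rho$ to $(\partial K)_r$}\big)=0.
\]
\end{lemma}

\begin{proof}
By a union bound over $C\rho^{-2}$ boxes, we may replace $K^\rho$ with a box $\Lambda_{\rho/4}(z)$, where $z\in K^\rho$. Let $y$ be a point of $\partial K$ closest to $z$, and let $I$ be the union of this box and the segment $[z,y]$. On the segment, the distance to $\partial K$ equals the distance to $y$. Thus $I\subset\Lambda_s(y)\cup K^s$ for all $s\le\rho/8$.

Let $r\le\rho/4$ and suppose that the connection occurs. By Lemma~\ref{l.outer}, a connected subset of $\omega$ of diameter at least $\rho/2$ meets both $I$ and $(\partial K)_r$. So $\omega$ connects either $\Lambda_s(y)$ to $\partial\Lambda_{\rho/5}(y)$, or $K^s$ to $(\partial K)_r$. The first event has probability at most $C(s/\rho)^\alpha$ by Lemma~\ref{l.arm}, and the second is controlled by \eqref{e.bdy}. Let $r\to0$ and then $s\to0$.
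\end{proof}

\section{The alternating exploration}\label{s.alt}

Let $U\subset\Lambda_1$ be a discrete domain, and let $A_0$ be a nonempty connected set of its vertices. For $n\ge1$, let $A_n$ consist of $A_{n-1}$ and all vertices joined to $A_{n-1}$ by a path in $\eta^1$ if $n$ is odd, or in $\eta^2$ if $n$ is even. Each $A_n$ is connected.

\begin{theorem}\label{t.alt}
For every $\eps>0$ there is $N$ such that the following holds for all $\delta\le1/N$, all $U$ and $A_0$ as above, and all boundary conditions $\xi^1,\xi^2$. With probability at least $1-\eps$, every path of $\omega$ in $U^\eps$ that meets $(A_3)_{1/N}$ is contained in $(A_N)_\eps$.
\end{theorem}

Result~\ref{rA} is the case of paths starting in $A_0$. We will also need paths that merely come close to $A_3$.

\subsection{Spins along the explored set}

The next lemma explains why the boundary conditions play no role.

\begin{lemma}\label{l.sign}
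Let $A$ be a nonempty connected set of vertices of $U$, and suppose that no edge of $U$ with exactly one endpoint in $A$ belongs to $\eta(\sigma)$. Let $V$ be a connected component of the graph $U\setminus A$. Then all faces of $U$ that have vertices both inside and outside $V$ carry the same spin, and each of them has a vertex in $A$.
\end{lemma}

\begin{proof}
Both $V$ and its complement in $U$ are connected, the latter because $A$ is. So the edges between them form a minimal cut, and their duals form a simple cycle in the planar dual of $U$. The faces in the statement are the members of this cycle other than the outer face. After the outer face is removed, they remain linked to one another across edges of the cut. Each of these edges has exactly one endpoint in $A$, so the spin does not change across it.
\end{proof}

\subsection{Proof of Result~\ref{rA}}

\begin{proof}[Proof of Theorem~\ref{t.alt}]
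We may assume $\eps<1$. We use parameters $s\le\eps/8$, $\rho=s/10$ and $r\le\rho/10$, to be chosen in this order, and we take $\delta\le r/100$.

\smallskip
\textit{Step 1: stopping the exploration.}
Let $\tau$ be the first $n\ge4$ such that $A_n\subset(A_{n-1})_r$. Each earlier round $n\ge4$ adds a point at distance more than $r$ from all previous ones. Hence $\tau\le4+(2/r+1)^2$ deterministically. We take $N$ larger than this bound and than $100/r$. Put
\[
A=A_{\tau-1},\qquad A'=A_\tau,\qquad\text{so that}\qquad A_3\subset A\subset A'\subset(A)_r .
\]

In a round $n$ that uses $\eta^i$, reveal $\sigma^i$ on all faces with a vertex in $A_n$. Given $A_{n-1}$, the event that $A_n$ equals a given set depends only on the spins of the faces touching that set. Let $A^i\in\{A,A'\}$ be the set produced by the last round that used $\eta^i$, and condition on everything revealed up to round $\tau$. Then $\sigma^1,\sigma^2,b$ are still independent, and $\sigma^i$ is an Ising model on the faces of $U$ with no vertex in $A^i$. All probabilities in Steps 2--4 are conditional.

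\smallskip
\textit{Step 2: reduction to the obstacle set.}
If the conclusion fails, then $\omega$ contains a lattice path $\pi\subset U^\eps$ that starts in $(A)_{3r}$, avoids $(A)_{2r}$, and ends at distance at least $\eps-\delta$ from $A$. This path stays at distance more than $r$ from $A'$, so it lies in one connected component $V$ of $U\setminus A'$. The component $V$ contains all vertices within $\eps/3$ of the endpoint of $\pi$. There are at most $C\eps^{-2}$ components containing a box of this size, and we fix one of them.

Let $V^i$ be the connected component of $U\setminus A^i$ that contains $V$. Let $F_i$ be the set of faces of $U$ with all four vertices in $V^i$. By Lemma~\ref{l.sign}, the other faces of $U$ adjacent to $F_i$ have been revealed and carry a common spin $s_i$. Define $\hat\sigma^i$ to be $s_i\sigma^i$ on $F_i$ and outside $U$, and $+$ on the remaining faces of $U$. Then $\hat\sigma^1,\hat\sigma^2$ are independent, and
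\begin{equation}\label{e.hat}
\hat\sigma^i\sim\mu_{F_i}^{\hat\xi^i},\qquad\text{where $\hat\xi^i=+$ on every face of $U\setminus F_i$.}
\end{equation}
All faces touching $\pi$ belong to $F_1\cap F_2$. Hence $\pi$ lies in the obstacle set $\hat W$ of $(\hat\sigma^1,\hat\sigma^2,b)$.

\smallskip
\textit{Step 3: paths near a rightmost point.}
Let $y$ be a rightmost vertex of $A$. If $\pi$ meets $\Lambda_s(y)$, then $y\in U^{\eps-s}$, and $\hat W$ connects $\Lambda_s(y)$ to $\partial\Lambda_{\eps/2}(y)$. In this case all faces meeting $\Lambda_{\eps/2}(y)$ lie in $U$. By \eqref{e.hat} and Lemma~\ref{l.arm}, the probability is at most $C(s/\eps)^\alpha$.

\smallskip
\textit{Step 4: the remaining paths.}
Suppose that $\pi$ avoids $\Lambda_s(y)$. Set
\[
X=\{z\in U^\eps:\ d(z,A)\le\rho,\ d(z,y)\ge s\}.
\]
Stopping $\pi$ when it first reaches distance $\rho$ from $A$, we see that $\hat W$ satisfies the event
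\[
\mathcal E=\big\{\text{$W\cap X$ contains a path from $(A)_{3r}$ to $\{d(\cdot,A)=\rho\}$ that avoids $(A)_{2r}$}\big\}.
\]
This event is decreasing in the spins.

We compare with simply connected domains by cutting along the horizontal half-line $J$ that goes right from $y$. This half-line is far from $X$. Indeed, let $z\in X$ be at distance $u$ from the point $y+(t,0)$ of $J$. That point is at distance $t$ from $A$, so $t\le\rho+u$. It follows that $10\rho\le d(z,y)\le\rho+2u$, and so $d(X,J)\ge4\rho$.

Let $F'$ be the set of faces contained in $\Lambda_2$ with no vertex in $A\cup J$. A face meeting $(X)_\rho$ lies in $U$ and does not touch $J$. If it belongs to $F_i$, then it belongs to $F'$; otherwise $\hat\xi^i=+$ on it. Lemma~\ref{l.shield} therefore gives
\[
\P(\text{$\hat W$ satisfies $\mathcal E$})\le c_\rho^{-2}\,\P'(\mathcal E),
\]
where under $\P'$ both spin configurations have law $\mu_{F'}^+$.

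Since $A\cup J$ is connected and unbounded, the complement of $F'$ is connected under adjacency. Thus each adjacency component $K$ of $F'$ is a discrete domain, and the configuration in $K$ has law $\P^+_K$. A path as in $\mathcal E$ stays at distance at least $2r$ from $A\cup J$, so it lies in the interior of one such $K$. It ends in $K^{\rho/2}$. It starts in $(\partial K)_{3r}$, because $A$ is disjoint from $K$. At most $C\rho^{-2}$ components have $K^{\rho/2}\ne\emptyset$. By Lemma~\ref{l.bdy}, we get $\P'(\mathcal E)\le\theta_\rho(r)$ for a deterministic function $\theta_\rho$ with $\theta_\rho(0+)=0$.

\smallskip
Altogether, the conclusion fails with probability at most
\[
C\eps^{-2}\big((s/\eps)^\alpha+c_\rho^{-2}\theta_\rho(r)\big).
\]
This is at most $\eps$ if we choose first $s$ and then $r$ small enough.
\end{proof}

\section{Identification of limits}\label{s.limits}

Fix a Jordan domain $D$ whose closure lies in the interior of $\Lambda_1$. Let $D_\delta$ be discrete domains whose boundaries converge uniformly to $\partial D$, up to reparametrization. Let $S^1,S^2\subset\partial D$ be disjoint finite sets of even size, possibly empty. We consider $(\eta^1_\delta,\eta^2_\delta,\omega_\delta)$ in $D_\delta$, with boundary conditions such that $\eta^i_\delta$ has $|S^i|$ sources, converging to the points of $S^i$.

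\subsection{Convergence of one current}

For an even set $S\subset\partial D$, let $\Gamma^S$ be the following random family of curves. Its \textbf{chords} join the points of $S$ in pairs and form the multiple $\sle(3)$ of the Ising model with alternating boundary conditions. Given the chords, its \textbf{loops} form independent nested $\cle(3)$ in the complementary domains.

The law of $\Gamma^S$ is conformally invariant. Its curves are simple and disjoint, and they meet $\partial D$ only at the endpoints of chords. Only finitely many exceed any given diameter. Each fixed point of $D$ is almost surely surrounded by arbitrarily small loops.

We use the \textbf{matching metric}. Two families are $\eps$-close if they admit a partial matching in which matched curves are uniformly $\eps$-close, up to reparametrization, and unmatched curves have diameter at most $\eps$. The following form of the known convergence is convenient.

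\begin{proposition}\label{p.one}
With probability tending to one, each component of $\eta^i_\delta$ can be traced by a path that uses each of its edges once. These paths can be chosen so that their family converges in distribution to $\Gamma^{S^i}$ in the matching metric.
\end{proposition}

\begin{proof}
For $S^i=\emptyset$, this is \cite[Theorem~6]{BH} in the form given in \cite[Lemma~7.2]{CX}.

In general, explore the leftmost interfaces between the sources. They converge uniformly to the chords \cite{CDHKS,Izy,BPW,PW}. The revealed faces and the exterior of $D_\delta$ are connected under adjacency. Hence the unrevealed faces split into discrete domains, and each has constant boundary spins. Since the chords are simple and disjoint, one of these domains approximates each complementary component of the chords. The others form pockets of vanishing diameter. By the connectedness just noted, a pocket touches a large domain in at most one vertex.

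Apply the sourceless case in the large domains. This yields the loops, and it shows that the components touching the boundaries of these domains have vanishing diameter. What is attached to each explored interface is therefore a union of even subgraphs of vanishing diameter. Inserting their Euler tours as detours does not change the limit of the interface.
\end{proof}

\subsection{Connections near the boundary}

Let $B_\delta$ be the union of the components of $\eta^1_\delta$ and $\eta^2_\delta$ that contain a source.

\begin{lemma}\label{l.confine}
For each $u>0$, the probability that $\omega_\delta$ contains a path of diameter at least $u$ that avoids $B_\delta$ and meets $(\partial D_\delta)_r$ tends to $0$ as $\delta\to0$ and then $r\to0$.
\end{lemma}

\begin{proof}
Condition on the components of $\eta^i_\delta$ that contain a source. The rest of $\eta^i_\delta$ is an even subgraph avoiding their vertices, with weight $x$ per edge. Each of these components touches $\partial D_\delta$. So the rest is $\eta(\hat\sigma^i)$ with $\hat\sigma^i\sim\mu_{F_i}^+$, where $F_i$ is the set of faces of $D_\delta$ not touching these components. A path of $\omega_\delta$ avoiding $B_\delta$ lies in the obstacle set of $(\hat\sigma^1,\hat\sigma^2,b)$. By monotonicity, it suffices to bound the $\P^+_{D_\delta}$-probability that $W\cap D_\delta$ contains a path of diameter at least $u$ meeting $(\partial D_\delta)_r$.

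Fix finitely many points $y_j$ that cut $\partial D$ into arcs of diameter less than $u/2$. By compactness, for each $v>0$ there is $s>0$ such that every connected subset of $(\partial D)_{2s}$ of diameter at least $u$ meets some $\Lambda_v(y_j)$. For small $\delta$, our path therefore connects either $D_\delta^s$ to $(\partial D_\delta)_r$, or some $\Lambda_v(y_j)$ to $\partial\Lambda_{u/3}(y_j)$. Apply Lemmas~\ref{l.bdy} and~\ref{l.arm}, and let $r\to0$ and then $v\to0$.
\end{proof}

\subsection{Convergence of clusters}

Let $\Gamma^1,\Gamma^2$ be independent copies of $\Gamma^{S^1},\Gamma^{S^2}$. We write $\ell\sim\ell'$ if two curves are equivalent in the sense of the introduction, $[\ell]$ for the class of $\ell$, and $\overline{[\ell]}$ for the closure of the union of its curves. In a coupling where the convergence in Proposition~\ref{p.one} is almost sure, $\ell_\delta$ denotes the traced component that converges to $\ell$.

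\begin{theorem}\label{t.limit}
Every sequence $\delta\to0$ has a subsequence along which the models can be coupled so that, almost surely, $\eta^i_\delta$ converges to $\Gamma^i$ and the following hold for all $\ell,\ell'\in\Gamma^1\cup\Gamma^2$:
\begin{enumerate}
\item\label{i.conn} for small $\delta$, the paths $\ell_\delta$ and $\ell'_\delta$ lie in the same cluster if and only if $\ell\sim\ell'$;
\item\label{i.haus} the cluster of $\ell_\delta$ converges to $\overline{[\ell]}$ in the Hausdorff metric.
\end{enumerate}
\end{theorem}

The limit does not depend on the subsequence, so the theorem gives joint convergence in distribution as $\delta\to0$.

\subsubsection{The coupling}
A \textbf{seed} is a closed square $q\subset D$ with rational corners. Let $A_n(q)$ be the exploration of Section~\ref{s.alt} in $D_\delta$, started from the vertices in $q$. For each seed $q$ and integer $k\ge1$, consider the least $N$ such that
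\begin{equation}\label{e.N}
\text{every path of $\omega_\delta$ in $D_\delta^{1/k}$ that meets $(A_3(q))_{1/N}$ is contained in $(A_N(q))_{1/k}$.}
\end{equation}
For each $k$, consider also the least $M$ such that no path of $\omega_\delta$ of diameter at least $1/k$ avoids $B_\delta$ and meets $(\partial D_\delta)_{1/M}$. By Theorem~\ref{t.alt} and Lemma~\ref{l.confine}, these countably many variables are tight as $\delta\to0$.

Pass to a subsequence and use Skorokhod's theorem, so that they converge almost surely to finite limits, together with the curves. Any other tight observables may be included as well. Then, almost surely:
\begin{enumerate}[label={\rm(P\arabic*)}]
\item\label{P1} For all $q$ and $k$, there is $N$ such that \eqref{e.N} holds for all small $\delta$.
\item\label{P2} Every subsequential Hausdorff limit of paths of $\omega_\delta$ avoiding $B_\delta$ is a point or a compact subset of $D$.
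\end{enumerate}

The two \textbf{sides} of a curve $\ell$ are the connected components of $D\setminus\ell$. Uniform convergence preserves winding numbers, which gives the next property.
\begin{enumerate}[label={\rm(P\arabic*)},resume]
\item\label{P3} Given a compact subset of each side of $\ell$, for small $\delta$ every lattice path in $D_\delta$ between these two sets meets $\ell_\delta$.
\end{enumerate}
Given one family, choose a point of $D$ on each of its curves. By independence, this point is surrounded by arbitrarily small loops of the other family. Hence:
\begin{enumerate}[label={\rm(P\arabic*)},resume]
\item\label{P4} For each curve $\ell$, the other family contains a loop $m(\ell)$ with points on both sides of $\ell$.
\end{enumerate}
Finally, a \textbf{chain} is a finite sequence of components of $\eta^1_\delta$ or $\eta^2_\delta$ in which consecutive members intersect. Given chains of bounded length, we can pass to a subsequence along which each member converges to a curve or to a point. Consecutive limits intersect, and this remains true after the points are deleted. Hence:
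\begin{enumerate}[label={\rm(P\arabic*)},resume]
\item\label{P5} Every subsequential limit of chains of bounded length is a point or a finite union of equivalent curves.
\end{enumerate}
The rest of the argument is deterministic.

\subsubsection{Connections in the bulk}

\begin{lemma}\label{l.bulk}
Suppose that, along a subsequence, connected subgraphs $\pi_\delta$ of $\omega_\delta$ converge to a compact set $\pi\subset D$ that meets a curve $\ell$. Single vertices are allowed. Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\pi\subset\overline{[\ell]}$;
\item if each $\pi_\delta$ meets $\ell'_\delta$, then $\ell\sim\ell'$, and $\ell_\delta$ and $\ell'_\delta$ are joined by a chain along a further subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be a side of $\ell$, and choose a seed $q\subset O$ whose interior meets $m=m(\ell)$. For small $\delta$, the path $m_\delta$ has a vertex in $q$, and it meets $\ell_\delta$ by \ref{P3}. Thus $\ell_\delta\subset A_3(q)$. Since $d(\pi_\delta,\ell_\delta)\to0$ and $\pi$ is a compact subset of $D$, property \ref{P1} gives the following. For every $p\in\pi$ outside $q$ and every large $k$,
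\begin{equation}\label{e.reach}
\text{for small $\delta$, a chain of bounded length joins $q$ to $\Lambda_{2/k}(p)$.}
\end{equation}

(a) Let $p\in\pi\setminus\ell$, and take for $O$ the side that does not contain $p$. For large $k$, the chain in \eqref{e.reach} meets $\ell_\delta$ by \ref{P3}. By \ref{P5}, a curve of $[\ell]$ meets $\Lambda_{2/k}(p)$. Let $k\to\infty$.

(b) We may assume $\ell\ne\ell'$. If one of the two curves has points on both sides of the other, then they intersect, and so do $\ell_\delta$ and $\ell'_\delta$ by \ref{P3}. Otherwise, there is a side $O$ of $\ell$ disjoint from $\ell'$, and a side $O'$ of $\ell'$ disjoint from $\ell$.

We claim that $O\cap O'=\emptyset$. If not, each contains the other by connectedness, so $\ell$ and $\ell'$ coincide as sets. They then belong to different families, and $m(\ell)$ is another curve of the family of $\ell'$ that meets $\ell'$. This is impossible.

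Let $m'=m(\ell')$ and pick $p\in m'\cap O'$. Enlarge $\pi_\delta$ by adding $m'_\delta$ and a subpath of $\ell'_\delta$ that joins $\pi_\delta$ to $m'_\delta$. The endpoints of this subpath stay away from $\partial D$, and $\ell'$ can touch $\partial D$ only at its ends. So, along a further subsequence, the enlarged graph still converges to a compact subset of $D$, which now contains $p$. The seed $q\subset O$ and the point $p\in O'$ lie on different sides of $\ell$, and also on different sides of $\ell'$. For large $k$, the chain in \eqref{e.reach} thus meets both $\ell_\delta$ and $\ell'_\delta$. By \ref{P5}, $\ell\sim\ell'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.limit}]
\textit{Part 1.} Suppose that two distinct curves $\ell,\ell'$ intersect. They do so at a point of $D$, because $S^1\cap S^2=\emptyset$. Apply Lemma~\ref{l.bulk}(b) to vertices of $\ell'_\delta$ converging to this point, along an arbitrary subsequence. It follows that $\ell_\delta$ and $\ell'_\delta$ are joined by a chain for all small $\delta$. By iteration, the same holds whenever $\ell\sim\ell'$.

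Conversely, suppose that $\omega_\delta$ connects $\ell_\delta$ to $\ell'_\delta$ along a subsequence. Cut a connecting path at its visits to $\ell_\delta$, $\ell'_\delta$ and the components in $B_\delta$. After erasing repetitions and passing to a subsequence, we get fixed curves $\ell=g^0,g^1,\dots,g^n=\ell'$, the intermediate ones being chords. For each $j$, the paths $g^j_\delta$ and $g^{j+1}_\delta$ are joined by a possibly trivial path of $\omega_\delta$ whose interior vertices avoid $B_\delta$. We may assume that these joining paths converge. If the limit is a point, then $g^j$ and $g^{j+1}$ intersect. Otherwise the limit lies in $D$ by \ref{P2}, and Lemma~\ref{l.bulk}(b) gives $g^j\sim g^{j+1}$. This proves \eqref{i.conn}.

\textit{Part 2.} By \eqref{i.conn}, every subsequential limit of the cluster of $\ell_\delta$ contains $\overline{[\ell]}$. For the other inclusion, let vertices $p_\delta$ of this cluster converge to $p$ along a subsequence. Take a path from $\ell_\delta$ to $p_\delta$, and keep the part after its last visit to $\ell_\delta\cup B_\delta$. Along a further subsequence, this part starts on $g_\delta$ for a fixed curve $g$, and $g\sim\ell$ by \eqref{i.conn}. By \ref{P2}, it converges to a point of $g$ or to a compact subset of $D$ meeting $g$. In both cases $p\in\overline{[g]}=\overline{[\ell]}$, using Lemma~\ref{l.bulk}(a) in the second.
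\end{proof}

\begin{remark}
The proof connects equivalent curves inside $\eta^1_\delta\cup\eta^2_\delta$. Therefore Theorem~\ref{t.limit} also holds for every configuration between $\eta^1_\delta\cup\eta^2_\delta$ and $\omega_\delta$. This is the two-current counterpart of the stability theorem of \cite{CX}.
\end{remark}

\section{Application to the free field and to switching}\label{s.app}

\subsection{Proof of Result~\ref{rB}}

Here $S^1=S^2=\emptyset$. We normalize the zero-boundary GFF $h$ in $D$ to have covariance $G_D$, the Green's function of $-\Delta$, and we put $\lambda=\sqrt{\pi/8}$. The two-valued set $\mathbb A_{-a,b}$ of \cite{ASW} is a thin local set, determined by the field, whose complementary components (\textbf{holes}) have boundary value $-a$ or $b$.

The holes of $\mathbb A_{-2\lambda,2\lambda}(h)$ are bounded by the loops of a $\cle(4)$. Inside such a loop $\gamma$, write $h=2\lambda\epsilon+h^\gamma$, where $\epsilon=\pm1$ and $h^\gamma$ has zero boundary values. We call
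\[
C=\gamma\cup\mathbb A_{-2\lambda,(2\sqrt2-2)\lambda}(\epsilon h^\gamma)
\]
a \textbf{GFF cluster} of level $1$ and sign $\epsilon$. In a hole of $C$, the boundary value of $h$ is either $2\sqrt2\lambda\epsilon=\sqrt\pi\,\epsilon$ or $0$. The hole is called \textbf{odd} or \textbf{even} accordingly. Repeating the construction in each hole, with the zero-boundary part of the field, gives the clusters of higher levels. The GFF clusters are disjoint compact subsets of $D$ of zero area, and only finitely many exceed any given diameter.

On the lattice, a cluster is \textbf{odd around} a face if a dual path from that face to infinity crosses an odd number of its edges in $\eta^1_\delta\triangle\eta^2_\delta$. Give the clusters independent fair signs. The \textbf{nesting field} $h_\delta$ at a face is the sum of the signs of the clusters that are odd around it.

\begin{theorem}[{\cite[Theorems 1.1 and 1.4, and Section~6]{DLQ1}}]\label{t.dlq}
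The field $\sqrt\pi\,h_\delta$, the outer and inner boundaries of the clusters of $\omega_\delta$, their signs and the parities of their holes converge jointly in distribution to $h$ and the corresponding data of its GFF clusters. The boundaries converge in the matching metric.
\end{theorem}

For a class $\K$ of $\Gamma^1\cup\Gamma^2$, let $\overline\K$ be the closure of the union of its loops. Let $\mathrm{odd}(\K)$ be the set of points outside $\overline\K$ that are surrounded by an odd number of loops of $\K$. The \textbf{level} of $\K$ is one plus the number of other classes whose closures surround it.

\begin{theorem}\label{t.gff}
Let $\Gamma^1,\Gamma^2$ be independent nested $\cle(3)$ in $D$, and give their classes independent fair signs $\epsilon_\K$. For every test function, the limit
\begin{equation}\label{e.h}
h=\lim_{n\to\infty}\ \sqrt\pi\sum_{\mathrm{level}(\K)\le n}\epsilon_\K\,\one_{\mathrm{odd}(\K)}
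\end{equation}
exists in $L^2$, and $h$ is a zero-boundary GFF. The map $\K\mapsto\overline\K$ is a bijection onto the GFF clusters of $h$. The cluster $\overline\K$ has sign $\epsilon_\K$, and the union of its odd holes is $\mathrm{odd}(\K)$. Moreover, $\eta^1_\delta$, $\eta^2_\delta$, the clusters of $\omega_\delta$ and $\sqrt\pi\,h_\delta$ converge jointly in distribution to $\Gamma^1$, $\Gamma^2$, $(\overline\K)_\K$ and $h$.
\end{theorem}

\begin{proof}
Include the objects of Theorem~\ref{t.dlq} in the coupling of Theorem~\ref{t.limit}. This gives a GFF $h$ coupled with $(\Gamma^1,\Gamma^2)$. A lattice cluster lies inside its outer boundary and outside its inner boundaries, while the boundaries of the holes are dense in a GFF cluster. Hence the macroscopic lattice clusters converge, one to one, to the GFF clusters in the Hausdorff metric.

\textit{The bijection.} By Theorem~\ref{t.limit}\eqref{i.haus}, each $\overline\K$ is a GFF cluster. By Theorem~\ref{t.limit}\eqref{i.conn}, different classes give different clusters. Conversely, let $C$ be a GFF cluster, with approximations $C_\delta$, and fix distinct $p,p'\in C$. For large $k$, take a seed $q\subset\Lambda_{1/k}(p)$ with $p$ in its interior. Applying \ref{P1} to $C_\delta$, and then \ref{P5}, we find a class that meets both $\Lambda_{1/k}(p)$ and $\Lambda_{2/k}(p')$. The closures of these classes are GFF clusters whose diameters are bounded below, so one of them occurs for infinitely many $k$. It contains $p$, and therefore equals $C$.

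\textit{Parities.} Let $C=\overline\K$ and $z\in D\setminus C$. The cluster $C_\delta$ is odd around $z$ exactly when the winding numbers about $z$ of the traced components in $C_\delta$ have an odd sum. For small $\delta$, components of $C_\delta$ of diameter less than $d(z,C)/2$ have winding number zero. The others are finitely many, and by Theorem~\ref{t.limit}\eqref{i.conn} they converge to loops of $\K$. Each loop of $\K$ surrounding $z$ arises in this way. So, for small $\delta$, $C_\delta$ is odd around $z$ if and only if $z\in\mathrm{odd}(\K)$. Theorem~\ref{t.dlq} now identifies $\mathrm{odd}(\K)$ with the union of the odd holes of $C$.

\textit{The field.} On the lattice, the signs are independent and fair given the currents. In the limit, the signs of the clusters $\overline\K$ are thus independent and fair given $(\Gamma^1,\Gamma^2)$, and we denote them by $\epsilon_\K$. Let $h^{(n)}$ be the $n$-th term of the sequence in \eqref{e.h}, and let $D^{(n)}$ be the union of the holes of the level-$n$ clusters. By construction, given the first $n$ levels, $h-h^{(n)}$ is a zero-boundary GFF in $D^{(n)}$. For a test function $f$,
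\[
\E\big[(h-h^{(n)},f)^2\big]=\E\iint G_{D^{(n)}}(z,w)f(z)f(w)\,dz\,dw .
\]
We have $G_{D^{(n)}}\le G_D$. For $z\neq w$, the kernel $G_{D^{(n)}}(z,w)$ vanishes for large $n$, since only finitely many clusters surround both points. Dominated convergence proves \eqref{e.h}. The joint law of all the limits is now determined, so the convergence holds without passing to a subsequence.
\end{proof}

Known properties of two-valued sets now become exact statements about $\cle(3)$.

\begin{corollary}
For two independent nested $\cle(3)$, the closure of every class almost surely has Hausdorff dimension $7/4$. The outermost class whose closure surrounds a given point has an odd number of loops around that point with probability $1/\sqrt2$.
\end{corollary}

\begin{proof}
The set $\mathbb A_{-a,b}$ has dimension $2-2\lambda^2/(a+b)^2$ by \cite{SSV}. The boundary value at a given point has mean zero, so it equals $b$ with probability $a/(a+b)$. Take $a=2\lambda$ and $a+b=2\sqrt2\lambda$.
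\end{proof}

\begin{remark}
In \cite{AHL}, the two magnetization fields are expressed as functions of $h$ and coin tosses. By the preprints \cite{CGS,HX}, a magnetization field and its nested $\cle(3)$ determine each other. Together with these results, Theorem~\ref{t.gff} supplies the reverse direction of bosonization: $h$ is a function of the two magnetization fields and the signs $\epsilon_\K$.
\end{remark}

\subsection{Proof of Result~\ref{rC}}

Let $S=S^1\cup S^2$. For $a\in S$, let $\K_a$ be the class of the chord that ends at $a$. Let $\mathbf C$ denote the family of compact sets $(\overline{\K_a})_{a\in S}$, together with the partition of $S$ according to the classes $\K_a$. We write $\mathbf E^{S^1,S^2}$ for expectation when the two families are independent copies of $\Gamma^{S^1}$ and $\Gamma^{S^2}$. On the lattice, $\mathbf C_\delta$ denotes the clusters of the sources and the partition that they induce.

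Fix a conformal map from $D$ onto the upper half-plane that is finite on $S$. If an even set $T\subset S$ has images $x_1<\dots<x_{2n}$, put
\[
Z_T=\operatorname{Pf}\Big(\frac{\one_{j\ne k}}{x_k-x_j}\Big)_{j,k=1}^{2n},\qquad Z_\emptyset=1.
\]

\begin{theorem}\label{t.switch}
As $\delta\to0$, $\mathbf C_\delta$ converges in distribution to $\mathbf C$, whose law is conformally invariant. Moreover, for every bounded measurable function $\Phi$,
\begin{equation}\label{e.switch}
Z_{S^1}Z_{S^2}\,\mathbf E^{S^1,S^2}\big[\Phi(\mathbf C)\big]=Z_{S}\,\mathbf E^{S,\emptyset}\big[\Phi(\mathbf C)\,\one_{\mathcal F}\big],
\end{equation}
where $\mathcal F$ is the event that each block of the partition contains an even number of points of $S^2$.
\end{theorem}

\begin{proof}
The convergence follows from Theorem~\ref{t.limit}. The laws of $\Gamma^{S^1}$ and $\Gamma^{S^2}$ are conformally invariant, and the construction of $\mathbf C$ commutes with homeomorphisms of closed domains. So the law of $\mathbf C$ is conformally invariant.

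The ratio $Z_{S^1}Z_{S^2}/Z_S$ is also conformally invariant. It therefore suffices to prove \eqref{e.switch} when $D$ is a rectangle with $S$ in the interior of one side, and $\Phi$ is continuous. Let $\langle T\rangle_\delta$ be the correlation of the spins at the lattice approximations of $T\subset S$, in the critical Ising model on the vertices of $D_\delta$ with free boundary conditions. The switching lemma \cite{GHS,Aiz} states that
\[
\langle S^1\rangle_\delta\,\langle S^2\rangle_\delta\ \E_\delta^{S^1,S^2}\big[\Phi(\mathbf C_\delta)\big]=\langle S\rangle_\delta\ \E_\delta^{S,\emptyset}\big[\Phi(\mathbf C_\delta)\,\one_{\mathcal F}\big],
\]
where the superscripts indicate the sources of the two currents. Both expectations converge, because $\mathcal F$ depends only on the partition.

Boundary correlations are Pfaffians of two-point functions \cite{GBK}. If $\varphi$ is the chosen conformal map, then $\delta^{-1}\langle\{a,a'\}\rangle_\delta$ converges to an absolute constant times $|\varphi'(a)\varphi'(a')|^{1/2}/|\varphi(a)-\varphi(a')|$; see \cite{Hon}. The constants and derivatives cancel in the ratio $\langle S^1\rangle_\delta\langle S^2\rangle_\delta/\langle S\rangle_\delta$, which hence converges to $Z_{S^1}Z_{S^2}/Z_S$. This proves \eqref{e.switch}.
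\end{proof}

We end with an example of how \eqref{e.switch} is used, in the same way as on the lattice.

\begin{corollary}
Let $x_1<x_2<x_3<x_4$. In the upper half-plane, take independent $\sle(3)$ curves from $x_1$ to $x_2$ and from $x_3$ to $x_4$. Decorate each with nested $\cle(3)$ on its two sides, independently. The two curves are joined by a finite sequence of intersecting curves with probability
\[
\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.
\]
\end{corollary}

\begin{proof}
Let $\Phi$ be the indicator that the partition has a single block, and let $p$ be the desired probability. For both ways of splitting $S=\{x_1,x_2,x_3,x_4\}$ used below, the right side of \eqref{e.switch} equals $Z_S\mathbf E^{S,\emptyset}[\Phi]$. For $S^1=\{x_1,x_2\}$, the left side is $p\,Z_{\{x_1,x_2\}}Z_{\{x_3,x_4\}}$. For $S^1=\{x_1,x_3\}$, the two chords must intersect, so the left side is $Z_{\{x_1,x_3\}}Z_{\{x_2,x_4\}}$. Equating the two gives the formula.
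\end{proof}

\end{document}
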